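\documentclass[oneside,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}

\title{Every slope characterises the cinquefoil}
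\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every rational number is a characterising slope for the torus knot $T_{2,5}$. This property was previously known only for the unknot, the trefoils and the figure-eight knot. The main new tool is an inequality, valid for all knots, which bounds the mod $2$ framed instanton homology of their surgeries from below by invariants defined in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

Write $S^3_{p/q}(K)$ for the oriented manifold obtained by $p/q$-surgery on a knot $K\subset S^3$. The slope $p/q$ is \emph{characterising} for $K$ if no knot other than $K$ produces this oriented manifold by $p/q$-surgery.

The strongest form of rigidity that a knot can have in this sense is that all of its slopes are characterising. Kronheimer, Mrowka, Ozsv\'ath and Szab\'o proved this for the unknot \cite{KMOS07}, and Ozsv\'ath and Szab\'o proved it in 2006 for the trefoils and the figure-eight knot \cite{OS19}. To our knowledge no further example has been found since. Later work has instead treated a fixed knot and a range of slopes, or a family of knots and a fixed slope. For instance, Baldwin and Sivek showed that every slope which is not a positive integer characterises $5_2$, while the slope $1$ does not \cite{BS24}, and Merz and Santoro showed that zero characterises all untwisted Whitehead doubles and all twist knots \cite{MS26}.

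In this paper we add a knot to the list. It is the first one of genus greater than one.

\begin{thm}\label{thm: main}
Every slope is characterising for the cinquefoil $T_{2,5}$.
\end{thm}

The same then holds for the mirror image $T_{2,-5}$. Together with the results quoted above, this settles the question for knots with at most five crossings.

\begin{corollary}
A knot with at most five crossings has a non-characterising slope if and only if it is $5_2$ or its mirror image.
\end{corollary}

Characterising slopes of torus knots have been studied by Ni and Zhang \cite{NZ14,NZ23} and by McCoy \cite{McC20}. Using the theorem of Farber, Reinoso and Wang that knot Floer homology detects $T_{2,5}$ \cite{FRW24}, Ni and Zhang proved that every slope greater than $-1$ is characterising for $T_{2,5}$, with the possible exceptions of $0$, $1$, $\pm\frac12$ and $\pm\frac13$ \cite{NZ23}. The non-positive integers are listed as open by Baldwin and Sivek in \cite{BS25}, where they prove that $T_{2,5}$ is determined by each of its traces. We treat all slopes $p/q\le 1$ by one argument, and we rely on \cite{NZ23} for the others.

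The difficulty with small slopes is that the Heegaard Floer groups of the surgery do not determine the knot Floer complex, nor even the genus. They leave room for fibered knots of any genus whose complex is that of a trefoil together with two square summands. We exclude these knots by comparing instanton homology in characteristics zero and two.

To state the comparison, let $k$ be $\Q$ or $\F_2$, and let $d_k(Y)$ be the smallest dimension of the framed instanton homology $I^\sharp(Y,w;k)$ as $w$ ranges over $H_1(Y;\Z/2)$. For every knot $K$ there are integers $r_k(K)\ge|\nu_k(K)|$ such that
\begin{equation}\label{eq: dimension}
d_k\big(S^3_{p/q}(K)\big)=q\,r_k(K)+|p-q\,\nu_k(K)|
\end{equation}
for all coprime $p$ and $q\ge1$. Unless $p/q=\nu_k(K)$, the dimension does not depend on $w$. This is due to Baldwin and Sivek for $k=\Q$ \cite{BS21,BS22b}, and to Li and Ye \cite{LY25} and Ghosh and Miller Eismeier \cite{GME25} for $k=\F_2$. We index $d$, $r$ and $\nu$ by the characteristic of $k$. The integers $r_2$ and $\nu_2$ are divisible by four \cite[Lemma~3.14]{GME25}. Finally, $\KHI(K)$ denotes the instanton knot homology of $K$, which is a complex vector space \cite{KM10a}.

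\begin{thm}\label{thm: inequality}
For every knot $K\subset S^3$ and either choice of sign,
\[
r_2(K)\pm\nu_2(K)\ \ge\ 4\big(\dim\KHI(K)-1-r_0(K)\pm\nu_0(K)\big).
\]
Moreover $r_2(K)\ge 2\big(\dim\KHI(K)-1\big)$.
\end{thm}

The proof is built on Bhat's exact triangle \cite{Bha23} and on the connected sum theorem of Daemi and Scaduto \cite{DS19}. The idea of combining this triangle with the doubling of singular instanton homology in characteristic two is due to Bhat, who used it to find $2$-torsion for the Poincar\'e sphere. On its own it gives $r_2\ge\dim\KHI-1$, which is not enough for Theorem~\ref{thm: main}. We gain a second factor of two from the mod $8$ grading, and we use local coefficients to bound $r_2+\nu_2$ and $r_2-\nu_2$ separately.

\begin{remark}
We do not know whether there are infinitely many knots all of whose slopes are characterising. Our argument uses results that are special to genus two, and it does not extend as it stands to the other knots $T_{2,2g+1}$.
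\end{remark}

Throughout, $\cong$ denotes orientation-preserving diffeomorphism, and Alexander polynomials are symmetric with $\Delta_K(1)=1$.

\subsection*{Overview of the proof.}
Suppose that $K\ne T_{2,5}$ shares its $p/q$-surgery with $T_{2,5}$, where $p/q\le1$. Following the strategy of \cite{OS19,BS24}, we first use Heegaard Floer homology to list the possible Alexander polynomials of $K$. We find that $K$ either has genus one, or is fibered with monodromy that is neither right-veering nor left-veering; see Proposition~\ref{prop: list}. Next we analyse the differentials on $\KHI(K)$ and prove that $\dim\KHI(K)\ge2r_0(K)+1$. By Theorem~\ref{thm: inequality}, this gives $r_2\pm\nu_2\ge4(r_0\pm\nu_0)$ for $K$. The cinquefoil, on the other hand, has $r_0+\nu_0=6$ and $r_2+\nu_2\le16$. Formula \eqref{eq: dimension} then shows that the two surgeries cannot have the same instanton homology over both $\Q$ and $\F_2$.

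\subsection*{Structure of the paper.}
Section~\ref{sec: HF} contains the Heegaard Floer arguments and ends with Proposition~\ref{prop: list}. In Section~\ref{sec: two}, which is independent of it, we prove Theorem~\ref{thm: inequality}. We deduce Theorem~\ref{thm: main} in Section~\ref{sec: main}.

\section{Some preliminary lemmas on Heegaard Floer homology}\label{sec: HF}

The goal of this section is to describe the knots that could share a small surgery with the cinquefoil. Heegaard Floer groups have coefficients in $\F_2$.

\begin{assumption}\label{assum 1}
The integers $p$ and $q\ge1$ are coprime, with $p/q\le1$, and $K$ is a knot such that $S^3_{p/q}(K)\cong S^3_{p/q}(T_{2,5})$. We call this manifold $Y$, and we write $g$ for the genus of $K$.
\end{assumption}

By \cite{Mos71}, the manifold $Y$ is Seifert fibered over the orbifold $S^2(2,5,10q-p)$.

Let $C=\mathit{CFK}^\infty(K)$, with its filtrations $i$ and $j$. For $\ell\in\Z$ set
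\[
A^+_\ell=C\{i\ge0\text{ or }j\ge\ell\},\qquad B^+=C\{i\ge0\},\qquad D_\ell=C\{i<0,\ j\ge\ell\}.
\]
These complexes are $\Z/2$-graded by the Maslov grading, and $H_*(B^+)=\HF^+(S^3)$ is even.

\begin{lem}\label{lem: even}
If $p\ne0$, then $H_*(A^+_\ell)$ is supported in even degrees for every $\ell$.
\end{lem}

\begin{proof}
By the rational surgery formula \cite{OS11}, the group $\HF^+(Y)$ is the homology of the cone of a map $\mathbb D\colon\mathbb A\to\mathbb B$. Here $\mathbb B$ is a sum of copies of $B^+$, the complex $\mathbb A$ is a sum of $q$ copies of each $A^+_\ell$, and $\mathbb D$ has even degree. Grade the cone so that $\mathbb A$ keeps its $\Z/2$-grading. The image of $\HF^\infty(Y)$ is then even if $p>0$ and odd if $p<0$, so this grading of $\HF^+(Y)$ is the same for $K$ and for $T_{2,5}$. We have an exact sequence of $\F_2[U]$-modules
\[
0\to\coker\mathbb D_*\to\HF^+_{\od}(Y)\to H_{\od}(\mathbb A)\to0 .
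\]
For the L-space knot $T_{2,5}$ the last term vanishes. Since $U$ acts surjectively on $H_*(\mathbb B)$, it acts surjectively on $\HF^+_{\od}(Y)$. Hence it acts surjectively on the group $H_{\od}(\mathbb A)$ associated with $K$. This group is finite-dimensional and $U$ is nilpotent on it, so it is zero.
\end{proof}

The torsion coefficients $t_\ell$ of $K$, for $\ell\ge0$, are defined by
\begin{equation}\label{eq: torsion}
\Delta_K(t)=1+(t-2+t^{-1})\sum_{\ell\in\Z}t_{|\ell|}\,t^\ell .
\end{equation}

\begin{lem}\label{lem: torsion}
Suppose that $p\ne0$. Then $\dim H_*(D_\ell)=t_\ell$ for all $\ell\ge0$. Moreover, either $g=1$ and $t_0=3$, or $K$ is fibered with $g\ge2$ and the only non-zero torsion coefficients are $t_0=t_{g-1}=1$.
\end{lem}

\begin{proof}
The complex $D_\ell$ is the kernel of the projection $A^+_\ell\to B^+$, which is surjective on homology. So $H_*(D_\ell)$ embeds in $H_*(A^+_\ell)$, and it is even by Lemma~\ref{lem: even}. Its dimension is therefore its Euler characteristic. A generator of $\HFK(K,a)$ with $a>\ell$ contributes $a-\ell$ generators to $D_\ell$, so this Euler characteristic is $t_\ell$.

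In particular $t_\ell\ge0$ for all $\ell$. The surgery formula for the Casson--Walker invariant \cite{BL90} shows that $K$ and $T_{2,5}$ have the same value of $\frac12\Delta''(1)$, that is,
\[
t_0+2\sum_{\ell\ge1}t_\ell=3 .
\]
Thus $K$ is non-trivial. We have $t_\ell=0$ for $\ell\ge g$, and $H_*(D_{g-1})=\HFK(K,g)$. This last group is non-zero \cite{OS04}, and it is one-dimensional only if $K$ is fibered \cite{Ghi08,Ni07}. The two cases in the statement are the only ones left.
\end{proof}

\begin{lem}\label{lem: genus two}
Suppose that $K$ is fibered and has the Alexander polynomial of $T_{2,5}$. If $K$ is not hyperbolic, then $K=T_{2,5}$.
\end{lem}

\begin{proof}
Suppose that $K$ is a satellite, with companion $J$ and winding number $w\ge 0$. Since $K$ is fibered, $J$ is fibered and $w\ne0$. So $\Delta_J(t^w)$ is a non-constant factor of $\Delta_K(t)$. The polynomial $t^2-t+1-t^{-1}+t^{-2}$ is irreducible and is not a polynomial in $t^{\pm2}$, so $w=1$ and $g(J)=2=g$. Schubert's formula for the genus of a satellite then shows that the pattern cobounds an annulus with a longitude of the solid torus. The pattern is therefore the core, which is a contradiction.

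Hence $K$ is a torus knot of genus two, that is, $K=T_{2,\pm5}$. For $T_{2,-5}$, the fiber slope has distance $|p+10q|$ from $p/q$, and by \cite{Mos71} this must equal $10q-p$. This forces $p=0$. But the oriented $0$-surgery determines the signature of a knot, and the two cinquefoils have different signatures.
\end{proof}

We call a fibered knot \emph{non-veering} if its monodromy is neither right-veering nor left-veering.

\begin{prop}\label{prop: list}
If $K$ satisfies Assumption~\ref{assum 1} and $K\ne T_{2,5}$, then one of the following holds.
\begin{enumerate}[(a)]
\item $K$ has genus one and $\Delta_K(t)=3t-5+3t^{-1}$.
\item $K$ is fibered and non-veering, of genus $s+1$ for some $s\ge1$, and
\[
\Delta_K(t)=(t-1+t^{-1})+(t-2+t^{-1})(t^s+t^{-s}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Note that for $s=1$ the polynomial in (b) is that of $T_{2,5}$.

Suppose first that $p=0$. Then $K$ is fibered of genus two \cite{Gab87}, with the Alexander polynomial of $T_{2,5}$, and it is hyperbolic by Lemma~\ref{lem: genus two}. A hyperbolic fibered knot whose $0$-surgery is not hyperbolic is non-veering \cite[Corollary~2.5]{BS25}, so (b) holds.

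Now let $p\ne0$. By Lemma~\ref{lem: torsion} and \eqref{eq: torsion}, we only have to prove that $K$ is non-veering when $g\ge2$. In a reduced model of $C$, the complex $D_{g-2}$ is
\[
\HFK(K,g)\longrightarrow\HFK(K,g-1)\longrightarrow\HFK(K,g).
\]
The outer terms are one-dimensional, the first map is the vertical differential of length one, and the second is the horizontal differential of length one. By the main theorem of Baldwin, Ni and Sivek \cite{BNS22}, the first map is non-zero exactly when the monodromy is not right-veering. Applied to the mirror image, the same theorem says that the second map is non-zero exactly when the monodromy is not left-veering.

Suppose that one of the two maps vanishes. Then
\[
\dim\HFK(K,g-1)\le\dim H_*(D_{g-2})=t_{g-2}.
\]
If $g\ge3$ this is impossible, since $t_{g-2}=0$ while the coefficient of $t^{g-1}$ in $\Delta_K$ is $-2$. So $g=2$ and $\dim\HFK(K,1)=1$. By Lemma~\ref{lem: genus two}, the knot $K$ is hyperbolic. Its monodromy is right-veering or left-veering, so it has non-zero fractional Dehn twist coefficient, and its pseudo-Anosov representative has no fixed points \cite[Theorem~2.1 and Proposition~2.9]{BS25}; see also \cite{Ni22}. Farber, Reinoso and Wang proved that no hyperbolic fibered knot of genus two in $S^3$ has both of these properties \cite[Theorem~A]{FRW24}.
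\end{proof}

\section{Instanton homology in characteristic two}\label{sec: two}

In this section $K$ is an arbitrary knot in $S^3$, and we prove Theorem~\ref{thm: inequality}. We run one argument in two settings. For a possibly empty link $L$ in a closed oriented $3$-manifold $M$, we define a vector space $\II(M,L)$ over a field $k$, and an integer $m$, as follows.
\begin{itemize}
\item \emph{The rational setting.} Here $k=\Q$, $m=2$ and $\II(M,L)=I^\sharp(M,L;\Q)$. This group is defined by adding to $L$ a split Hopf link, with a bundle that is non-trivial on its peripheral tori \cite{KM11a}.
\item \emph{The mod $2$ setting.} Here $k=\F_2$ and $m=4$. The group $\II(M,L)$ is the singular instanton homology of $(M\#T^3,L)$, for the determinant-one gauge group and the bundle dual to a circle factor of $T^3$ \cite{KM11b}.
\end{itemize}
In the mod $2$ setting $\II(M)$ has a relative $\Z/8$-grading and an involution of degree four, and the quotient by this involution is $I^\sharp(M;\F_2)$; see \cite{Sca15}. So in both settings $\dim\II(M)=\frac m2\dim I^\sharp(M;k)$. If $M$ is a rational homology sphere, we normalise the $\Z/2$-grading of $\II(M)$ so that the Euler characteristic is $\frac m2|H_1(M)|$.

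Let $R=\Z[u,u^{-1}]$, and let $\cC$ be the complex of free $R$-modules that defines $\II(S^3,K)$ with local coefficients along $K$. We recover $\II(S^3,K)$ by setting $u=1$ and taking coefficients in $k$. We write $E$ for this complex when $K$ is the unknot. The flat connections then form $m/2$ copies of $S^2$, and $E$ is a free module of rank $m$, supported in even degrees, with zero differential \cite{KM11a,KM11b}. A crossing change induces an isomorphism on homology once a certain Laurent polynomial, non-zero modulo $2$, is inverted \cite[\S5]{KM11b}, \cite[\S3]{KM13}. Hence for every knot
\begin{equation}\label{eq: generic}
\dim_{k(u)}H_*\big(\cC\otimes k(u)\big)=m .
\end{equation}

The next statement collects what we need about the $\mathcal S$-complex of a knot. Part (2) is the connected sum theorem for a knot and an admissible link, with local coefficients.

\begin{thm}[{Daemi--Scaduto \cite[\S\S6--8]{DS19}; see also \cite[Theorem~3.46]{DS24}}]\label{thm: DS}
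There is a finitely generated free $\Z/2$-graded $R$-module $\widetilde C$ of Euler characteristic one, with odd endomorphisms $d$ and $\chi$ such that $d^2=\chi^2=d\chi+\chi d=0$. These data depend only on $K$, and they have the following properties.
\begin{enumerate}
\item At $u=1$, the rational homology of $(\widetilde C,d)$ is $I^\natural(K;\Q)$.
\item In each of the two settings, $\cC$ is chain homotopy equivalent over $R$ to
\[
(\widetilde C\otimes_RE,\ d\otimes1+\chi\otimes A),
\]
where $A\colon E\to E$ is the $v$-map associated with a basepoint on the unknot.
\end{enumerate}
\end{thm}

We use (2) to identify $\cC$ with this tensor product. Recall also that $\dim I^\natural(K;\Q)=\dim\KHI(K)$ \cite[Proposition~1.4]{KM11a}. Let $A_1$ be the integer matrix obtained from $A$ by setting $u=1$.

\begin{lem}\label{lem: A}
In the rational setting, $A_1$ is conjugate over $\Q$ to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. In the mod $2$ setting, $A_1$ vanishes modulo $2$.
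\end{lem}

\begin{proof}
The first claim is the computation $A_1=\left(\begin{smallmatrix}0&2\\0&0\end{smallmatrix}\right)$, by which $I^\sharp(S^3,K)$ is identified with the homology of the cone of $2\chi$ in \cite[Theorem~8.13]{DS19}.

For the second, recall that the $v$-map is the operator defined by the Euler class of the oriented plane bundle over the configuration space that is attached to the basepoint. Near the singular locus, the adjoint bundle is the sum of this plane bundle and a trivial line. Modulo $2$, the Euler class is therefore the class $w_2$ of the $SO(3)$ basepoint bundle at a nearby non-singular point. This class does not depend on the point, so we may move the point onto a torus $\Sigma\subset T^3$ which misses the unknot and on which the bundle is non-trivial.

Let $\Sigma\times D^2$ be a neighbourhood of $\{0\}\times\Sigma$ in the cylinder $\mathbb R\times T^3$. The bundle is admissible on its boundary, which is a $3$-torus. By the gluing theorem, our operator is computed from the relative invariant of $\Sigma\times D^2$ with the class $w_2$ inserted. This invariant lies in the instanton homology of the $3$-torus, which has two generators, in degrees differing by four. The flat connection on $\Sigma\times D^2$ has index zero and restricts to one of these generators. Since $w_2$ has degree two, the relative invariant lies in a degree where the group vanishes. So the operator is zero on $\II(S^3,\text{unknot})$. As $E$ has zero differential, this means that $A_1\equiv0$ modulo $2$.
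\end{proof}

For a parity $\epsilon\in\{\ev,\od\}$ and an odd map $\partial$, we write $\rank_\epsilon\partial$ for the rank of the component of $\partial$ that takes values in parity $\epsilon$. Let $v$ be an indeterminate, and define
\[
\rho_\epsilon=\rank_\epsilon(d+v\chi)\ \text{ over }\Q(u,v),\qquad
b_\epsilon=\rho_\epsilon-\rank_\epsilon\big(d|_{u=1}\big)\ \text{ over }\Q .
\]
The numbers $b_\epsilon\ge0$ are the same in the two settings. Let $\Lambda$ be the localisation of $k[u]$ at the ideal $(u-1)$, which is a discrete valuation ring. Let $\beta_\epsilon$ be the number of cyclic summands in the torsion submodule of $H_\epsilon(\cC\otimes\Lambda)$.

\begin{lem}\label{lem: count}
We have $\dim\KHI(K)=1+2b_{\ev}+2b_{\od}$. Moreover $\beta_\epsilon\ge b_\epsilon$ in the rational setting, and $\beta_\epsilon\ge4b_\epsilon$ in the mod $2$ setting.
\end{lem}

\begin{proof}
Let $N$ be the rank of $\widetilde C$, and let $\partial=d\otimes1+\chi\otimes A$. Since $d+v\chi$ is a differential and $\widetilde C$ has Euler characteristic one, we have $N-2\rho_{\ev}-2\rho_{\od}\ge1$.

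Let $X$ be an $m\times m$ matrix of indeterminates. It is diagonalisable over an extension field, with eigenvalues that are transcendental over $\Q(u)$. Hence $\rank_\epsilon(d\otimes1+\chi\otimes X)=m\rho_\epsilon$. Ranks cannot increase when we substitute $A$ for $X$ or reduce modulo $2$, so $\rank_\epsilon\partial\le m\rho_\epsilon$ over $k(u)$. By \eqref{eq: generic},
\[
m=mN-2\rank_{\ev}\partial-2\rank_{\od}\partial\ \ge\ m(N-2\rho_{\ev}-2\rho_{\od})\ \ge\ m .
\]
It follows that $N-2\rho_{\ev}-2\rho_{\od}=1$, and that $\rank_\epsilon\partial=m\rho_\epsilon$ over $k(u)$ for both parities. The first of these equalities and Theorem~\ref{thm: DS}(1) give the formula for $\dim\KHI(K)$. The second, together with the Smith normal form over $\Lambda$, gives
\[
\beta_\epsilon=m\rho_\epsilon-\rank_\epsilon\big(\partial|_{u=1}\big),
\]
where the last rank is taken over $k$.

In the mod $2$ setting, $\partial|_{u=1}$ is a sum of four copies of $d|_{u=1}$ by Lemma~\ref{lem: A}. Its rank is at most $4(\rho_\epsilon-b_\epsilon)$, so $\beta_\epsilon\ge4b_\epsilon$.

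In the rational setting, Lemma~\ref{lem: A} identifies $\partial|_{u=1}$ with the map $(d+v\chi)|_{u=1}$ over $\Q[v]/(v^2)$. Consider the Smith normal form over $\Q[[v]]$ of the component with values in parity $\epsilon$. It has at most $\rho_\epsilon$ non-zero entries, and exactly $\rho_\epsilon-b_\epsilon$ of them are units. Modulo $v^2$, a unit contributes two to the rank over $\Q$, and any other entry contributes at most one. So the rank is at most $2\rho_\epsilon-b_\epsilon$, and $\beta_\epsilon\ge b_\epsilon$.
\end{proof}

We now relate the numbers $\beta_\epsilon$ to surgeries. Write $M_n=S^3_n(K)$. Let $W$ be the composite of the two $2$-handle cobordisms $M_n\to M_{n+1}\to M_{n+2}$ that appear in Floer's exact triangles. The cocore of the first handle and the core of the second form a sphere $S\subset W$ with $S\cdot S=-2$. We write $\Psi_w\colon\II(M_n)\to\II(M_{n+2})$ for the map induced by $W$ with the bundle dual to a $2$-cycle $w$.

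\begin{thm}[{Bhat \cite[Theorem~5.1]{Bha23}; see also \cite[\S2.3]{BLY25}}]\label{thm: Bhat}
In both settings there is an exact triangle
\[
\cdots\to\II(M_n)\xrightarrow{\ f\ }\II(M_{n+2})\longrightarrow\II(S^3,K)\xrightarrow{\ h\ }\II(M_n)\to\cdots
\]
whose maps are homogeneous modulo $2$, with odd total degree. The map $h$ is induced by the trace of the surgery, with singular locus the core disc. The map $f$ has the form $\pm\Psi_w\pm\Psi_{w+S}$, where $w\cdot S$ is even.
\end{thm}

In \cite{Bha23} the two terms of $f$ are defined on the complement of $S$, and they correspond to the two central flat connections on $\partial\nu(S)=\mathbb{RP}^3$. They are identified with $\Psi_w$ and $\Psi_{w+S}$ by stretching the neck along $\partial\nu(S)$. Indeed, the trivial connection on $\nu(S)$ is unobstructed, and any other instanton on $\nu(S)$ raises the index by at least four. This argument takes place near $S$, so it applies in both settings.

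\begin{lem}\label{lem: cokernel}
Let $n$ be odd with $|n|$ sufficiently large. Then $f$ preserves the $\Z/2$-grading, and the odd parts of $\II(M_n)$ and $\II(M_{n+2})$ have the same dimension. The restriction $f_{\od}$ of $f$ to these parts satisfies
\[
\dim\coker f_{\od}\ \le\
\begin{cases}
\frac12\big(r_k(K)+\nu_k(K)\big)&\text{if }n<0,\\[2pt]
\frac12\big(r_k(K)-\nu_k(K)\big)&\text{if }n>0 .
\end{cases}
\]
\end{lem}

\begin{proof}
Denote the right-hand side by $e$. By \eqref{eq: dimension}, the odd part of $I^\sharp(M_i;k)$ has dimension $e$ for $i=n,n+1,n+2$, whatever the bundle.

Each of $\Psi_w$ and $\Psi_{w+S}$ is a composite of two maps $\II(M_i)\to\II(M_{i+1})$, possibly with a non-trivial bundle on $M_{n+1}$. A bundle on the cobordism $M_i\to M_{i+1}$ is determined by its restriction to the boundary, and for either choice the map belongs to one of Floer's exact triangles \cite[Theorem~2.1]{Sca15}. The third term of this triangle is $\II(S^3)$, which has dimension $m/2$ and is supported in one parity. The dimensions of $\II(M_i)$ and $\II(M_{i+1})$ differ by $m/2$, and so do their Euler characteristics. So the map preserves the $\Z/2$-grading, and it is either surjective with even kernel or injective with even cokernel. In both cases it is an isomorphism on odd parts. Hence $\Psi_w$ and $\Psi_{w+S}$ preserve the $\Z/2$-grading and are isomorphisms on odd parts.

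In the rational setting the odd parts have dimension $e$, and there is nothing more to prove. In the mod $2$ setting they have dimension $2e$. The maps $\Psi_w$ and $\Psi_{w+S}$ are homogeneous for the $\Z/8$-grading, and by the index formula their degrees differ by
\[
2\big((w+S)^2-w^2\big)=4\,w\cdot S-4\equiv4\pmod 8 .
\]
Choose an odd degree $a$, and let $P\subset\II(M_n)$ be the sum of the homogeneous parts of degrees $a$ and $a+2$. Because of the involution of degree four, $\dim P=e$. The spaces $\Psi_w(P)$ and $\Psi_{w+S}(P)$ are supported in disjoint sets of degrees, and $\Psi_w$ is injective on $P$. So $f$ is injective on $P$. Thus $f_{\od}$ has rank at least $e$, and its cokernel has dimension at most $e$.
\end{proof}

\begin{lem}\label{lem: torsion bound}
In both settings, $2\beta_{\ev}\le r_k(K)+\nu_k(K)$ and $2\beta_{\od}\le r_k(K)-\nu_k(K)$.
\end{lem}

\begin{proof}
Take $n$ as in Lemma~\ref{lem: cokernel}, and let $\epsilon$ be the parity of $\II(S^3,K)$ that $h$ sends to the even part of $\II(M_n)$. Let $\epsilon'$ be the other parity. Since the triangle has odd total degree, there are exact sequences
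\begin{gather*}
0\to\coker f_{\od}\to\II_\epsilon(S^3,K)\xrightarrow{\ h\ }\ker f_{\ev}\to0,\\
0\to\coker f_{\ev}\to\II_{\epsilon'}(S^3,K)\xrightarrow{\ h\ }\ker f_{\od}\to0 .
\end{gather*}
The kernel and cokernel of $f_{\od}$ have the same dimension, so
\[
\dim\II_\epsilon(S^3,K)-\dim\II_{\epsilon'}(S^3,K)=\dim\II_{\ev}(M_n)-\dim\II_{\ev}(M_{n+2}).
\]
This is $m$ if $n<0$ and $-m$ if $n>0$. As $\cC$ has Euler characteristic $m$, the parity $\epsilon$ is even if $n<0$ and odd if $n>0$.

The map $h$ is induced by a cobordism of pairs whose singular locus is a disc, so it is also defined with local coefficients along this disc. The outgoing end carries no knot, so the local system is trivial there. We obtain a map of $\Lambda$-modules
\[
\tilde h\colon H_*(\cC\otimes\Lambda)\to\II(M_n)\otimes_k\Lambda,
\]
induced by a chain map that specialises at $u=1$ to the one inducing $h$. The target is free, so $\tilde h$ vanishes on torsion. By the universal coefficient theorem, $H_\epsilon(\cC\otimes\Lambda)\otimes_\Lambda k$ embeds in $\II_\epsilon(S^3,K)$. The torsion classes therefore reduce to a subspace of dimension $\beta_\epsilon$ on which $h$ vanishes. By the first exact sequence, $\beta_\epsilon\le\dim\coker f_{\od}$, and Lemma~\ref{lem: cokernel} completes the proof.
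\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: inequality}]
Lemmas~\ref{lem: count} and~\ref{lem: torsion bound} give, omitting $K$ from the notation,
\[
8b_{\ev}\le r_2+\nu_2,\qquad 8b_{\od}\le r_2-\nu_2,\qquad 2b_{\ev}\le r_0+\nu_0,\qquad 2b_{\od}\le r_0-\nu_0 .
\]
Recall that $2b_{\ev}+2b_{\od}=\dim\KHI(K)-1$. The first and fourth inequalities yield
\[
r_2+\nu_2\ge4\big(\dim\KHI(K)-1-2b_{\od}\big)\ge4\big(\dim\KHI(K)-1-r_0+\nu_0\big),
\]
and the second and third yield the statement with the other sign. Adding the first two inequalities gives $r_2\ge2(\dim\KHI(K)-1)$.
\end{proof}

\section{Proof of the main theorem}\label{sec: main}

We return to the situation of Section~\ref{sec: HF}, and we argue by contradiction.

\begin{assumption}\label{assum 2}
The knot $K$ and the manifold $Y$ are as in Assumption~\ref{assum 1}, and $K\ne T_{2,5}$.
\end{assumption}

It will be convenient to rewrite \eqref{eq: dimension} as
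\begin{equation}\label{eq: max}
d_k\big(S^3_{p/q}(K)\big)=\max\big\{q(r_k+\nu_k)-p,\ q(r_k-\nu_k)+p\big\}.
\end{equation}

\begin{lem}\label{lem: dims}
We have $d_0(Y)=6q-p$ and $d_2(Y)\le16q-p$. In particular $r_0(K)+\nu_0(K)\le6$.
\end{lem}

\begin{proof}
The cinquefoil has $r_0=\nu_0=3$ \cite{BS21}. Its $9$-surgery is a lens space, whose framed instanton homology has dimension $9$ over any field \cite{Sca15}. So it satisfies $r_2+|9-\nu_2|=9$, and since $r_2\ge|\nu_2|$ this gives $r_2=\nu_2\le9$. These numbers are divisible by four, so they are at most $8$. As $p\le q$, the first two claims follow from \eqref{eq: max} for $T_{2,5}$. The last claim follows from \eqref{eq: max} for $K$.
\end{proof}

We recall some properties of $V=\KHI(-S^3,K)$, which has the same dimension as $\KHI(K)$. It has a $\Z/2$-grading and an Alexander grading $V=\bigoplus_jV_j$, with graded Euler characteristic $\Delta_K(t)$. We have $\dim V_j=\dim V_{-j}$, the top Alexander grading is $g$, and $\dim V_g=1$ if $K$ is fibered \cite{KM10a,KM10b}.

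Li and Ye use bypass exact triangles to construct two spectral sequences from $V$ to $\C$ \cite[Theorem~3.20]{LY21}. Their differentials are odd. Those of the first sequence raise the Alexander grading, and those of the second lower it. A choice of inner product on the graded pieces of $V$ lifts the two spectral sequences to differentials $d_+$ and $d_-$ on $V$, each with one-dimensional homology. We denote by $\partial_\pm$ the component of $d_\pm$ of Alexander degree $\pm1$. This is the differential of the first page, and it does not depend on the choice.

For $j\in\Z$, the \emph{bent complex} $A_j(V)$ is $V$ with the differential equal to $d_+$ on $V_{>j}$, to $d_++d_-$ on $V_j$, and to $d_-$ on $V_{<j}$. The \emph{dual bent complex} $A^\vee_j(V)$ is $V$ with the following differential: on $V_{>j}$ it is $d_-$ followed by the projection to $V_{\ge j}$, on $V_{<j}$ it is $d_+$ followed by the projection to $V_{\le j}$, and on $V_j$ it is zero. Set
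\[
a(V)=\sum_j\big(\dim H(A_j(V))-1\big),\qquad a^\vee(V)=\sum_j\big(\dim H(A^\vee_j(V))-1\big).
\]
We use the following three facts.
\begin{enumerate}[(F1)]
\item By the large surgery formula \cite{LY21} and \eqref{eq: dimension}, we have $a(V)=r_0(K)+\nu_0(K)$ and $a^\vee(V)=r_0(K)-\nu_0(K)$.
\item There is a scalar $\lambda\ne0$ such that $\partial_+\partial_-=\lambda\,\partial_-\partial_+$ \cite[\S6.2]{LY22}.
\item If $K$ is fibered and its monodromy is not right-veering, then $V_g$ lies in the image of $\partial_+$ and $V_{-g}$ lies in the image of $\partial_-$. This is due to Baldwin and Sivek \cite[\S1.4]{BS22a}; see also \cite{BLY25}. Passing to the mirror image dualises $V$ and its differentials \cite[\S3]{LY21}. So if the monodromy is not left-veering, then $\partial_-$ is non-zero on $V_g$ and $\partial_+$ is non-zero on $V_{-g}$.
\end{enumerate}

A \emph{square} at height $j$ is a four-dimensional subspace of $V$ with a basis $x$, $\partial_+x$, $\partial_-x$, $\partial_+\partial_-x$, where $x\in V_j$ is homogeneous for the $\Z/2$-grading.

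\begin{lem}\label{lem: squares}
In case (b) of Proposition~\ref{prop: list}, the inner product can be chosen so that
\[
V=V'\oplus Q_s\oplus Q_{-s}
\]
as a graded space with the two differentials $d_\pm$, where $Q_{\pm s}$ is a square at height $\pm s$. The summand $V'$ has graded Euler characteristic $t-1+t^{-1}$, and
\[
a(V')=a(V)-4,\qquad a^\vee(V')=a^\vee(V)-4 .
\]
\end{lem}

\begin{proof}
By (F2), the space $V$ is a graded module over the four-dimensional algebra
\[
\mathcal A=\C\langle\partial_+,\partial_-\rangle/(\partial_+^2,\ \partial_-^2,\ \partial_+\partial_--\lambda\,\partial_-\partial_+).
\]
This is a Frobenius algebra, with socle spanned by $\partial_+\partial_-$. Since $K$ is non-veering, (F3) provides homogeneous elements $x\in V_s$ and $x'\in V_{-s}$ such that $\partial_-\partial_+x$ and $\partial_+\partial_-x'$ are non-zero. These two vectors lie in different Alexander gradings, so $x$ and $x'$ generate a free submodule $Q_s\oplus Q_{-s}$ of rank two. Free modules over a Frobenius algebra are injective, so this submodule has a graded complement $V'$.

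Choose the inner product so that the three summands are orthogonal, and so are the two parities. The squares are acyclic for both $\partial_+$ and $\partial_-$, so the later pages of both spectral sequences lift to $V'$. Thus $d_\pm$ preserve the decomposition, and they agree with $\partial_\pm$ on the squares.

The vectors $\partial_+x$ and $\partial_-x'$ span $V_g$ and $V_{-g}$, which are even because $\Delta_K$ has leading coefficient $1$. So $Q_{\pm s}$ has graded Euler characteristic $t^{\pm s}(t-2+t^{-1})$, which gives that of $V'$. Finally, for a square at height $i$, the complexes $A_j$ and $A^\vee_j$ are acyclic if $j\ne i$, and they have two-dimensional homology if $j=i$.
\end{proof}

In case (a) of Proposition~\ref{prop: list} we set $V'=V$. In both cases $V'$ has one-dimensional homology for each of $d_\pm$, and $\dim V'_j=\dim V'_{-j}$. In particular $\dim V'$ is odd, so every term in the sums defining $a(V')$ and $a^\vee(V')$ is non-negative.

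\begin{lem}\label{lem: top}
Let $G\ge1$ be the top Alexander grading of $V'$, and let $c=\dim V'_G$. Then $H(A_{G-1}(V'))$ and $H(A_{1-G}(V'))$ both have dimension at least $2c-1$.
\end{lem}

\begin{proof}
Let $Z=H(V'_{<G},d_-)$. The differential $d_-$ induces a map $\delta_-\colon V'_G\to Z$, whose cone computes $H(V',d_-)=\C$. So either $\delta_-$ is injective and $\dim Z=c+1$, or $\delta_-$ is surjective and $\dim Z=c-1$.

In $A_{G-1}(V')$, the space $V'_G$ is a subcomplex with zero differential, and the quotient is $(V'_{<G},d_-)$. The connecting map $\delta_+\colon Z\to V'_G$ applies $\partial_+$ to the component of a cycle in grading $G-1$. Since $\partial_+$ vanishes on $V'_G$, (F2) gives
\[
\delta_+\delta_-=\partial_+\partial_-=\lambda\,\partial_-\partial_+=0\quad\text{on }V'_G .
\]
Hence $\delta_+$ has rank at most one in the first case, and it is zero in the second. In both cases
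\[
\dim H(A_{G-1}(V'))=c+\dim Z-2\rank\delta_+\ge2c-1 .
\]
The claim for $A_{1-G}(V')$ follows by exchanging $d_+$ and $d_-$ and reversing the Alexander grading.
\end{proof}

\begin{prop}\label{prop: KHI large}
Under Assumption~\ref{assum 2}, we have $\dim\KHI(K)\ge2r_0(K)+1$.
\end{prop}

\begin{proof}
Let $\kappa$ be the Euler characteristic of $V'_1$, so that $\kappa=3$ in case (a) and $\kappa=1$ in case (b). By (F1) and Lemmas~\ref{lem: dims} and~\ref{lem: squares}, we have $a(V')\le2\kappa$ in both cases.

We first show that the top grading $G$ of $V'$ is $1$. This is clear in case (a). In case (b), suppose that $G\ge2$. Then $V'_G$ is non-zero with Euler characteristic zero, so its dimension is at least two. The indices $G-1$ and $1-G$ are distinct, and Lemma~\ref{lem: top} gives $a(V')\ge4$, which is a contradiction.

Now Lemma~\ref{lem: top} gives $2\dim V'_1-2\le a(V')\le2\kappa$, that is, $\dim V'_1\le\kappa+1$. This dimension is at least $\kappa$ and has the same parity as $\kappa$, so it equals $\kappa$. Thus $V'_1$ and $V'_{-1}$ are both supported in even degree. As $d_-$ is odd, it has no component from $V'_1$ to $V'_{-1}$. Since its homology is one-dimensional,
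\[
\rank(d_-\colon V'_1\to V'_0)+\rank(d_-\colon V'_0\to V'_{-1})=\tfrac12(\dim V'-1).
\]
The first of these ranks is a lower bound for the rank of the differential of $A^\vee_0(V')$, and the second is a lower bound for that of $A_0(V')$. Therefore
\[
\dim H(A_0(V'))+\dim H(A^\vee_0(V'))\le\dim V'+1 .
\]
For $j\ne0$, each of $A_j(V')$ and $A^\vee_j(V')$ is either $(V',d_+)$ or $(V',d_-)$, and so has one-dimensional homology. It follows that $a(V')+a^\vee(V')\le\dim V'-1$.

In case (b), passing from $V'$ to $V$ adds $8$ to both sides of this inequality, by Lemma~\ref{lem: squares}. So in both cases (F1) gives $2r_0(K)=a(V)+a^\vee(V)\le\dim V-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Slopes greater than $1$ are characterising by \cite{NZ23}. If some slope $p/q\le1$ is not characterising, then there is a knot $K$ that satisfies Assumption~\ref{assum 2}. All the invariants below are those of $K$. Theorem~\ref{thm: inequality} and Proposition~\ref{prop: KHI large} give
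\[
r_2+\nu_2\ge4(r_0+\nu_0),\qquad r_2-\nu_2\ge4(r_0-\nu_0).
\]
By Lemma~\ref{lem: dims} and \eqref{eq: max} over $\F_2$, we have
\[
r_2+\nu_2\le16,\qquad q(r_2-\nu_2)\le16q-2p .
\]
Hence $r_0+\nu_0\le4$ and $q(r_0-\nu_0)\le4q-\frac12p$. Now \eqref{eq: max} over $\Q$ yields
\[
d_0(Y)\le\max\big\{4q-p,\ 4q+\tfrac12p\big\}.
\]
Since $p\le q$, both terms on the right are strictly smaller than $6q-p$. This contradicts Lemma~\ref{lem: dims}.
\end{proof}

\end{document}
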